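\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\Sig}{\Sigma}
\newcommand{\ol}{\overline}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\st}{\operatorname{st}}
\newcommand{\GV}{\ol{GV}_{g,N}}
\newcommand{\Qm}{Qmap^\eps_{g,N}}
\newcommand{\GIT}{S^N\P^1\qu SL_2(\C)}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}
\title{Gravitating vortices on surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the moduli space of gravitating vortices, with the complex structure and the zeros of the Higgs field allowed to vary. We compactify it by adding solutions on nodal curves whose metrics have hyperbolic cusps at the nodes. The resulting space is compact and Hausdorff under the Gromov topology. This holds for all couplings and volumes in genus zero and one, and above an explicit coupling in higher genus. The space is homeomorphic either to a moduli space of $\eps$-stable quasimaps, with $\eps$ an explicit function of the parameters, or to the GIT quotient of the space of binary forms. The second case includes the Einstein--Bogomol'nyi equations.
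\end{abstract}

\maketitle
\tableofcontents

The space of smooth curves of genus $g$ with an effective divisor of degree $N$ has a sequence of compactifications $\Qm$, indexed by a weight $0<\eps\le 1$. They are the spaces of $\eps$-stable quasimaps to $\C\qu\C^*$ of Ciocan-Fontanine, Kim and Maulik \cite{CKM}, or equivalently the quotients of Hassett's spaces \cite{Has} by the symmetric group. At the boundary the curve acquires nodes. The points of the divisor, which are the base points of the quasimap, stay away from the nodes, and at most $1/\eps$ of them can coincide. In genus zero one needs $\eps N>2$, and for smaller weights the natural space is the GIT quotient $\GIT$. We show that all these spaces are moduli spaces of gravitating vortices.

Let $L$ be a line bundle of degree $N\geq 1$ on a compact Riemann surface $C$ of genus $g$, and let $\phi$ be a holomorphic section with divisor $D$. Fix $\alpha,\tau>0$. A {\em gravitating vortex} consists of a K\"ahler form $\omega$ and a Hermitian metric $h$ on $L$ such that
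\begin{equation}\label{eq:orig}
iF_h+\tfrac12(|\phi|_h^2-\tau)\,\omega=0,\qquad
S_\omega+\alpha(\Delta_\omega+\tau)(|\phi|^2_h-\tau)=c .
\end{equation}
Here $S_\omega$ is the Gauss curvature and $\Delta_\omega$ is the non-negative Laplacian. If $V=\int\omega$, integration gives $V>4\pi N/\tau$ and $c=2\pi(2-2g-2\alpha\tau N)/V$. The equations were introduced by \'Alvarez-C\'onsul, Garcia-Fernandez and Garc\'ia-Prada \cite{AGG} as a reduction of the K\"ahler--Yang--Mills equations. For $c=0$ they are the Einstein--Bogomol'nyi equations of cosmic strings, studied by Yang \cite{Yang}.

Fix $g,N,\alpha,\tau,V$, and let $C$ and $D$ vary. The space of solutions is in general not compact, because the metric can develop long thin necks. We therefore allow $C$ to be nodal, and ask that at each node the metric have two hyperbolic cusps, along which $|\phi|^2_h\to\tau$. We call such solutions {\em stable vortices}, and denote the set of their isomorphism classes by $\GV$. We assume that $N\geq3$ if $g=0$, and that
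\begin{equation}\label{eq:ass}
V>4\pi N/\tau,\qquad c+\alpha\tau^2>0 .
\end{equation}
The second inequality follows from the first if $g\le1$. For $g\geq2$ it says that $\alpha>4\pi(g-1)/(\tau^2V-4\pi N\tau)$. When $c<0$ we define
\begin{equation}\label{eq:epsorig}
\eps:=2\alpha\tau-2\sqrt{-\alpha c},
\end{equation}
which is positive by \eqref{eq:ass}.

\begin{theorem}\label{thm:cpt}
Assume \eqref{eq:ass}. The space $\GV$ is compact and Hausdorff under the Gromov topology. The solutions on smooth curves form a dense open subset, unless $c<0$ and $\eps=1$.
\end{theorem}

The moduli problem was raised by \'Alvarez-C\'onsul, Garcia-Fernandez, Garc\'ia-Prada and Pingali \cite{AGGP}. They proposed \eqref{eq:orig} as an analytic approach to the moduli of curves with divisors, and conjectured a description in genus zero by $\GIT$ (\cite[Conjecture 5.6]{AGGP}). Garcia-Fernandez, Pingali and Yao \cite{GPY} solved the existence problem for $c\geq0$. They left as an expectation that the moduli space is then compact and maps continuously onto the GIT quotient. Limits in which the volume varies were studied by Yao \cite{Yao}. The closest earlier result is that of the five authors of \cite{AGGPY}. They prove uniqueness in the absence of automorphisms. From it they obtain, for $c\ge0$, a bijection between an open part of the moduli space and the stable locus of the GIT quotient, and for $g\geq1$ a bijection with pairs $(C,D)$ in a range of the parameters. Degenerations of $C$ are not treated in these works.

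Our second result identifies the whole compactified space.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:ass}.
\begin{enumerate}
\item If $c<0$ and $\eps N>2-2g$, there is a homeomorphism
$$\Psi:\Qm\to\GV .$$
Both sides are empty if $\eps>1$.
\item In the remaining cases $g=0$, and either $c\geq0$ or $\eps N\le 2$. Then there is a homeomorphism
$$\Psi:\GIT\to\ol{GV}_{0,N}.$$
All the solutions live on smooth curves, except for a single one when $c<0$, $\eps N=2$ and $N$ is even.
\end{enumerate}
The inverse of $\Psi$ sends a solution to the class of its pair $(C,D)$, after contracting rational tails of degree exactly $1/\eps$ in case {\rm(a)}.
\end{theorem}

Part (b) confirms the expectation of \cite{GPY}, and proves the conjectured description by binary forms at the level of topological spaces. We do not discuss complex or K\"ahler structures on $\GV$. We also do not treat the range $g\geq 2$, $c+\alpha\tau^2\le0$, where the answer has to be different (Remark \ref{rem:weak}).

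The idea of the proof comes from the work of Venugopalan \cite{V} on ordinary vortices. There the area form is chosen so that nodes become infinitely long cylinders. Along such an end a vortex tends to the zero level of the moment map. This keeps base points away from the nodes, and it gives the linearized equation a spectral gap on the necks. A Hitchin--Kobayashi correspondence on each component then assembles into a homeomorphism with the space of quasimaps. The limiting holonomies and gradient lines that Mundet i Riera and Tian \cite{MT} find for metrics that are smooth across the nodes do not appear.

In \eqref{eq:orig} the area form is an unknown, and cannot be chosen. We show that under \eqref{eq:ass} the equations produce such ends by themselves. A region where $\phi$ is small is positively curved, so it cannot be long. Hence the necks contain no base points and are asymptotically hyperbolic, and the scheme of \cite{V} can be carried out with cusps in place of cylinders. The correspondence on each component is Theorem \ref{thm:HK}. As a step towards it we need an existence criterion on smooth curves for parameters not covered by \cite{GPY,AGGPY}, and we include a proof (Proposition \ref{prop:smooth}).

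Section \ref{sec:curves} describes the algebraic moduli spaces, and Section \ref{sec:prelim} collects properties of a single solution. Sections \ref{sec:cpt} and \ref{sec:glue} prove compactness and gluing. Section \ref{sec:HK} determines which pairs carry a solution. Theorems \ref{thm:cpt} and \ref{thm:main} are proved in Section \ref{sec:homeo}.

\section{Nodal curves and quasimaps}\label{sec:curves}

\subsection{Pairs and their degenerations}
A {\em pair} $(C,D)$ of type $(g,N)$ consists of a connected compact nodal curve of arithmetic genus $g$ and an effective divisor $D=\sum n_jp_j$ of degree $N$, where the $p_j$ are distinct smooth points. We write $\Sig$ for the complement of the nodes. Its Euler characteristic is $\chi:=2-2g$. Each component of $\Sig$ is a compact Riemann surface with finitely many punctures. The pair has finite automorphism group exactly when no component has a non-zero holomorphic vector field vanishing at the punctures and at the $p_j$.

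Pairs $(C_k,D_k)$ {\em converge} to $(C,D)$ if there is a family of nodal curves $\mathcal C\to(S,0)$ with central fiber $C$, a sequence $s_k\to0$ in $S$, and isomorphisms $C_k\simeq\mathcal C_{s_k}$ under which $D_k\to D$. Near a node of $C$ the fibers are the {\em necks}
$$A_t=\{xy=t,\ |x|,|y|<1\},\qquad t=t(s),$$
which we take to be disjoint from the divisors (see \cite[Chapter XI]{ACG}). Away from the nodes we trivialize the family smoothly. We do so preserving $x$ and $y$ at the two ends of each neck, and preserving a holomorphic coordinate near each $p_j$. Any compact subset of $\Sig$ is then a subset of $\Sig_k$ for large $k$, and the complex structures converge smoothly on it.

\subsection{Stability}
Let $\eps>0$. Consider a surface $\Sig'$ of genus $g'$ with $\ell$ punctures, and a divisor $D'=\sum n_jp_j$ of degree $N'\geq0$ on it. Its {\em $\eps$-degree} is $2g'-2+\ell+\eps N'$.

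\begin{definition}
The component $(\Sig',D')$ is {\em strictly stable} if its $\eps$-degree is positive and $\eps n_j<1$ for all $j$. It is a {\em critical tail} if $\Sig'\simeq\C$, $D'=np$ and $\eps n=1$. A pair is {\em $\eps$-stable} if all components have positive $\eps$-degree and $\eps n_j\le1$ for all $j$. It is {\em $\eps$-polystable} if every component is strictly stable or a critical tail.
\end{definition}

Suppose $\eps N>\chi$. A quasimap to $\C\qu\C^*$ is a curve with a line bundle and a section that does not vanish at the nodes, so it is the same as a pair. The coarse moduli space $\Qm$ of $\eps$-stable pairs is empty for $\eps>1$. For $\eps\le1$ it is the quotient by $S_N$ of Hassett's space $\ol M_{g,(\eps,\dots,\eps)}$. This is a projective variety in which smooth curves with distinct points are dense \cite[Theorem 2.1]{Has}. An irrational $\eps$ may be replaced here by a nearby rational number. We give $\Qm$ its analytic topology.

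\begin{lemma}\label{lem:st}
Suppose $\eps N>\chi$. Contracting the critical tails defines a bijection $\st$ from the isomorphism classes of $\eps$-polystable pairs to $\Qm$. If $\eps$-polystable pairs $(C_k,D_k)$ converge to an $\eps$-polystable pair $(C,D)$, then $\st(C_k,D_k)\to\st(C,D)$.
\end{lemma}
\begin{proof}
Two critical tails cannot meet, since then $g=0$ and $\eps N=2$. Contracting a critical tail replaces a puncture of the adjacent component by a point of multiplicity $1/\eps$, and so preserves its $\eps$-degree. The result is $\eps$-stable. The inverse attaches a critical tail at every point of multiplicity $1/\eps$.

For the second statement, order the points of $D_k$ so that they converge. Choose an extra point on each critical tail of $C$ and extend it to a section of the family. Give the extra points weight one. Then $C$ is a weighted stable curve, and so is $C_k$ for large $k$. These curves converge in the corresponding Hassett space. The morphism that forgets the extra points \cite[Theorem 4.3]{Has} contracts the components of non-positive $\eps$-degree, so it sends them to $\st(C_k,D_k)$ and $\st(C,D)$.
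\end{proof}

A divisor on $\P^1$ is {\em GIT stable} if $2n_j<N$ for all $j$. It is {\em GIT polystable} if it is GIT stable or equals $\frac N2(p+p')$ with $p\ne p'$. The points of $\GIT$ are the orbits of polystable divisors. For $N\geq3$ the stable ones are dense.

\section{Preliminaries: gravitating vortices on surfaces with cusps}\label{sec:prelim}

\subsection{Definitions}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. To an area form $\mu=\rho\,\frac i{2\pi}dz\wedge d\bar z$ we attach the metric $2\rho|dz|^2$. Its Gauss curvature is $K=-(\log\rho)_{z\bar z}/\rho$, and its Riemannian area form is $2\pi\mu$. We use the normalizations
$$\Delta f=f_{z\bar z}/\rho=dd^cf/\mu,\qquad \langle df,df'\rangle=\operatorname{Re}(f_zf'_{\bar z})/\rho .$$
Set
$$\mu=\frac{\tau\omega}{4\pi},\quad \Phi=e^u=\frac{|\phi|^2_h}{\tau},\quad a=2\alpha\tau,\quad \kappa=\frac{2c}\tau,\quad v=\frac{\tau V}{4\pi},$$
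and write $B=1-\Phi$ and $G=\Phi|du|^2$. By the Poincar\'e--Lelong formula, \eqref{eq:orig} becomes
\begin{align}
dd^cu&=\delta_D-B\mu,\label{eq:V1}\\
K&=\kappa+a(\Delta\Phi+B)=\kappa+a(G+B^2).\label{eq:V2}
\end{align}
Here $\mu$ is smooth, and $u$ is smooth except that $u-n_j\log|z|^2$ is smooth at $p_j$. The functions $\Phi$ and $G$ are smooth. Conversely, $(\mu,u)$ determines $(L,\phi,\omega,h)$ up to isomorphism. Conditions \eqref{eq:ass} read $v>N$ and $\kappa+a>0$, and for $\kappa<0$ we have $\eps=a-\sqrt{a|\kappa|}$.

For $\kappa<0$, let $\nu_t$ be the complete metric of curvature $\kappa$ on $A_t$, with the node removed if $t=0$. The metric $\nu_0$ is the cusp with density $2/(|\kappa||x|^2\log^2|x|^2)$. As $t\to0$, $\nu_t\to\nu_0$ smoothly on compact subsets of $\{0<|x|<1\}$.

\begin{definition}
Let $\Sig$ be a punctured compact Riemann surface and $D$ an effective divisor on it, possibly zero. A {\em vortex} on $(\Sig,D)$ with constants $(a,\kappa)$, $a>0$, is a solution $(\mu,u)$ of \eqref{eq:V1} and \eqref{eq:V2}. If there are punctures, we require that $\kappa<0$, and that $u$ and $w:=\log(\mu/\nu_0)$ be bounded near each of them. A {\em stable vortex} on a pair $(C,D)$ is a vortex on each component of $\Sig$, all with the same constants. An isomorphism is an isomorphism of curves that preserves $\mu$ and $u$.
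\end{definition}

The set $\GV$ consists of the classes of stable vortices of type $(g,N)$ with the given constants and with $\int\mu=v$.

\subsection{Asymptotic behavior at the cusps}
Suppose $\nu$ is a metric of constant curvature $\kappa<0$ on an open set disjoint from $D$, and $\mu=e^w\nu$. There the equations are equivalent to
\begin{equation}\label{eq:hyp}
\Delta_\nu u=e^w(e^u-1),\qquad \Delta_\nu\tilde w=|\kappa|(e^w-1),\qquad \tilde w:=w+a(e^u-1-u).
\end{equation}

\begin{lemma}\label{lem:decay}
At each puncture, $u$, $w$ and all their covariant derivatives tend to zero.
\end{lemma}
\begin{proof}
Lift the cusp to the hyperbolic plane. Interior estimates for \eqref{eq:hyp} bound all derivatives of $u$ and $\tilde w$. Take points tending to the puncture along which $u$ tends to its upper limit, and move their lifts to a fixed base point by isometries. A subsequence converges to a solution of \eqref{eq:hyp} on the whole plane, for which $u$ is maximal at the base point. There $e^u-1\le0$, so $\limsup u\le0$. In the same way $\liminf u\geq0$. Now $\tilde w-w\to0$, and the same argument for $\tilde w$ gives $w\to0$. The derivatives tend to zero by interpolation.
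\end{proof}

The horocycles around a puncture have length tending to zero. So we may integrate by parts freely with tensors whose derivatives are bounded. Stokes' theorem and the Gauss--Bonnet formula give
\begin{equation}\label{eq:area}
\int_\Sig B\mu=\deg D,\qquad \kappa\int_\Sig\mu=\chi(\Sig)-a\deg D .
\end{equation}
In particular, for $\kappa\neq0$ the area is determined by the constants. On a component without zeros the maximum principle gives $u=0$, so $\mu$ is a complete metric of curvature $\kappa$. On any other component it gives $u<0$.

The next estimate is of the kind used in \cite{GPY} for $c\geq0$.

\begin{lemma}\label{lem:K}
Every vortex with $D\neq0$ satisfies $\kappa+aB^2\le K\le 3+a$.
\end{lemma}
\begin{proof}
The lower bound is \eqref{eq:V2}. Where $G>0$, differentiating $u_{z\bar z}=-B\rho$ gives
$$\Delta\log G=K+2-5B+2B^2\Phi/G+2B\operatorname{Re}\big((\log G)_z/u_z\big).$$
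At a zero of $\Phi$ this holds by continuity, with $1/u_z=0$. By Lemma \ref{lem:decay}, $G$ attains its maximum. At that point $K\le 5B-2\le3$. Hence $\kappa+aG\le3$ everywhere, and the claim follows from \eqref{eq:V2}.
\end{proof}

\subsection{The linearized equations}
If $\mu$ is varied by $dd^c\xi$ and $u$ by $\eta$, the linearized equations are
\begin{equation}\label{eq:lin}
\Delta\xi=-\kappa\xi+aB\eta+\lambda,\qquad \Delta\eta=\Phi\eta-B\Delta\xi,
\end{equation}
with $\lambda$ a constant. On closed surfaces the following lemma comes from the moment map picture of \cite{AGGP}. We give a direct computation that allows cusps.

\begin{lemma}\label{lem:ker}
Let $(\xi,\eta)$ be a bounded real solution of \eqref{eq:lin} at a vortex on a connected surface. Then $X=\rho^{-1}\xi_{\bar z}\,\partial_z$ is a holomorphic vector field. It vanishes at the punctures and on $D$, and $\eta=Xu$.
\end{lemma}
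\begin{proof}
All covariant derivatives of $\xi$ and $\eta$ are bounded, by interior estimates. Bochner's formula says that $\int|\bar\partial X|^2\mu=\int((\Delta\xi)^2-K|d\xi|^2)\mu$. We also have
$$\Phi|\eta-Xu|^2=\Phi\eta^2-2\eta\langle d\Phi,d\xi\rangle+G|d\xi|^2 .$$
Substituting $K=\kappa+a(G+B^2)$, we obtain
\begin{align*}
\int\Big(|\bar\partial X|^2&+a|d\eta+B\,d\xi|^2+a\Phi|\eta-Xu|^2\Big)\mu\\
&=\int\Big((\Delta\xi)^2-\kappa|d\xi|^2+a|d\eta|^2+a\Phi\eta^2+2a\langle d(B\eta),d\xi\rangle\Big)\mu\\
&=\int\Big(\Delta\xi\,(\Delta\xi+\kappa\xi-aB\eta)+a\eta\,(\Phi\eta-\Delta\eta-B\Delta\xi)\Big)\mu=0 .
\end{align*}
So $X$ is holomorphic, and $\eta=Xu$ away from $D$. Since $u_z$ has a pole at each $p_j$, the field $X$ vanishes there. At a puncture $X$ has bounded length, so its coefficient is $O(|x||\log|x||)$.
\end{proof}

\subsection{Solutions with symmetry}
The weight $\eps$ enters through the next proposition. Its first step is an argument of Matsushima--Lichnerowicz type, as in \cite{AGG2}. Its second step uses the momentum coordinate of \cite{HS}.

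\begin{proposition}\label{prop:sym}
Let $n\geq1$, and let $(\Sig,D)$ be $(\C,n\cdot0)$ or $(\P^1,n\cdot 0+n\cdot\infty)$. Up to dilations, there is at most one vortex on $(\Sig,D)$ with given constants and area. If one exists, then $\eps n=1$ in the first case, and $\eps n<1$ in the second case when $\kappa<0$.
\end{proposition}
\begin{proof}
{\sc Step 1}: {\em The vortex is rotationally symmetric.}
Let $R=z\partial_z+\bar z\partial_{\bar z}$. Define $\eta=Ru$, and define $\dot w$ by $\mathcal L_R\mu=\dot w\mu$. Both functions are smooth, and they are bounded by Lemma \ref{lem:decay}. Differentiating the equations along $R$ gives
$$\Delta\eta=\Phi\eta-B\dot w,\qquad \Delta(\dot w-aB\eta)=-\kappa\dot w .$$
On $\P^1$ choose $\xi$ with $\Delta\xi=\dot w$. On $\C$ put $\xi=(\dot w-aB\eta)/|\kappa|$. In both cases $(\xi,\eta)$ is a bounded solution of \eqref{eq:lin}. By Lemma \ref{lem:ker}, $\eta=\gamma zu_z$ for a constant $\gamma$. Evaluating at $0$ gives $\gamma=2$. So $zu_z$ is real, which means that $u$ is radial. Then $\mu=-dd^cu/B$ is radial too.

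{\sc Step 2}: {\em A first integral.}
Put $t=\log|z|^2$, $\Theta=|z|^2\rho$ and $m=du/dt$. Let $s\in(0,v')$ be the $\mu$-area of the disc of radius $|z|$, where $v'$ is the total area. Then $ds/dt=\Theta$. Integrating \eqref{eq:V1} and \eqref{eq:V2} over that disc gives
$$\frac{dm}{ds}=-B,\qquad \frac{d\Theta}{ds}=\frac{d\log\Theta}{dt}=1-an-\kappa s+aBm .$$
Since $\Theta=0$ and $m=n$ at $s=0$, it follows that
$$\Theta=q(s)-\tfrac a2m^2,\qquad q(s):=\tfrac a2n^2+(1-an)s-\tfrac\kappa2s^2 .$$
For $\kappa<0$ we can write
\begin{equation}\label{eq:q}
q(s)=\tfrac12\big(n\sqrt a-s\sqrt{|\kappa|}\big)^2+(1-\eps n)s .
\end{equation}
On $\C$, Lemma \ref{lem:decay} shows that $\Theta$, $m$ and $d\log\Theta/dt$ tend to zero at the cusp. So $v'$ is a double root of $q$, and the minimum of $q$ on $(0,\infty)$ is zero. By \eqref{eq:q}, $\eps n=1$. On $\P^1$ with $\kappa<0$, \eqref{eq:area} shows that $q$ is minimal at $v'/2$, where $q\geq\Theta>0$. By \eqref{eq:q}, $\eps n<1$.

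{\sc Step 3}: {\em Uniqueness.}
As a function of $s$, $m$ satisfies $\Phi=1+m'>0$ and
$$m''=(1+m')\,\frac{m}{q(s)-\frac a2m^2}.$$
Its boundary values are $m(0)=n$, and $m(v')=0$ or $-n$ in the two cases. The fraction is strictly increasing in $m$ on the interval where its denominator is positive. So the difference of two solutions has no positive interior maximum, and $m$ is unique. It determines $\Phi$ and $\Theta$, and it determines $t$ up to an additive constant.
\end{proof}

\subsection{Known results on closed surfaces}
We use the following results, stated in our normalization.

\begin{theorem}\label{thm:known}
Let $(C,D)$ be a pair with $C$ smooth, and let $n=\max n_j$. Fix $a>0$ and the area $v>N$.
\begin{enumerate}
\item {\rm(\cite[Theorem 1.1]{AGGPY})} If $g\geq1$, or if $D$ has at least three distinct points, there is at most one vortex.
\item {\rm(\cite[Theorem 1.3]{AGGPY})} If $g=0$ and a vortex exists, then $D$ is GIT polystable.
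\item {\rm(\cite[Theorems 1.1 and 1.2]{GPY})} If $g=0$, $aN\le2$ and $D$ is GIT polystable, a vortex exists.
\item {\rm(A case of \cite[Theorem 1.4]{AGGPY})} If $g\geq1$, $v>2N$ and $an<1$, a vortex exists.
\end{enumerate}
\end{theorem}

\section{Gromov compactness}\label{sec:cpt}

\begin{definition}[Gromov convergence]
Stable vortices $(\mu_k,u_k)$ on $(C_k,D_k)$ {\em Gromov converge} to a stable vortex $(\mu,u)$ on $(C,D)$ if the constants converge, the pairs converge, and $(\mu_k,\Phi_k)\to(\mu,\Phi)$ smoothly on compact subsets of $\Sig$. A subset of $\GV$ is closed in the {\em Gromov topology} if it contains all Gromov limits of its sequences.
\end{definition}

By \eqref{eq:area}, no area is lost in the necks. For a given type $(g,N)$, define
$$\mathcal P:=\{(a,\kappa):\ -a<\kappa<0,\ \ (\kappa+a)N>\chi\}.$$
The last inequality is equivalent to $v>N$.

\begin{theorem}[Gromov compactness]\label{thm:gromov}
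Consider a sequence of stable vortices of type $(g,N)$. Suppose that either
\begin{enumerate}
\item their constants converge to a point of $\mathcal P$, or
\item $g=0$, and the constants and the area $v>N$ are fixed, with $\kappa\geq0$.
\end{enumerate}
Then a subsequence Gromov converges to a stable vortex.
\end{theorem}

\subsection{Convergence near the base points}
We begin with local limits. Consider stable vortices whose constants converge, with $\lim a_k>0$. By Lemma \ref{lem:K} their curvatures are uniformly bounded. For any points $x_k\in\Sig_k$, let $f_k:\D\to\Sig_k$ be the immersed discs of Lemma \ref{lem:chart}, with densities $\rho_k$. Let $\psi_k$ be the Newtonian potential solving $(\psi_k)_{z\bar z}=-B_k\rho_k$ on $\D$. By \eqref{eq:V1},
$$f_k^*\Phi_k=e^{\psi_k}|\varphi_k|^2,\qquad f_k^*G_k=e^{\psi_k}|\varphi_k'+(\psi_k)_z\varphi_k|^2/\rho_k,$$
with $\varphi_k$ holomorphic. The $\varphi_k$ are uniformly bounded, because $\Phi_k\le1$. The functions $\psi_k$ and $\log\rho_k$ are bounded in $W^{2,p}_{loc}$ for all $p<\infty$, and bootstrapping with \eqref{eq:V2} bounds all their derivatives. So a subsequence of $(\rho_k,\psi_k,\varphi_k)$ converges smoothly on compact subsets of $\D$. We call $\varphi=\lim\varphi_k$ a {\em local limit} at $x_k$.

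\begin{proposition}[Base points stay in the thick part]\label{prop:thick}
Consider stable vortices of type $(g,N)$ with $a_k\to a>0$, $\kappa_k\to\kappa>-a$ and $\liminf v_k>N$. The injectivity radius at the points of $D_k$ is bounded below. After passing to a subsequence, there are holomorphic embeddings $f_k^1,\dots,f^r_k:\D\to\Sig_k$ with disjoint images and the following properties.
\begin{enumerate}
\item The pullbacks of $(\mu_k,\Phi_k)$ by $f^j_k$ converge smoothly to an area form and a function that vanishes exactly at $0$. The points of $D_k$ lie in these discs, and their coordinates tend to $0$.
\item The functions $u_k$ are uniformly bounded on $\Sig_k^\circ:=\Sig_k\setminus\bigcup_jf_k^j(\frac12\D)$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\sc Step 1}: {\em No local limit vanishes identically.}
Suppose one does, at $x_k$. Then $\Phi_k\to0$ uniformly on the ball of radius $r_0$ about $x_k$, with $r_0$ as in Lemma \ref{lem:chart}. Any local limit at points within distance $r_0/2$ of $x_k$ vanishes on an open set, and hence identically. Repeating this, we find that $\Phi_k\to0$ uniformly on the ball of radius $R$ about $x_k$, for every $R$.

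By Lemma \ref{lem:K}, on this ball $K_k\geq\delta:=(\kappa+a)/2$ for large $k$. Take $R>\pi/\sqrt\delta$. By the Bonnet--Myers argument, no minimizing geodesic from $x_k$ has length $R$. So the component of $x_k$ is compact and is contained in the ball. It has no punctures, so it is all of $C_k$, and its area is at most $2/\delta$. Then $v_k-N=\int\Phi_k\mu_k\to0$, a contradiction.

{\sc Step 2}: {\em The injectivity radius.}
Suppose it tends to zero at $p_k\in D_k$. By Lemma \ref{lem:loop}, the number of preimages of $p_k$ in $\frac12\D$ tends to infinity. Each is a zero of $\varphi_k$. By Hurwitz's theorem the local limit vanishes identically, contradicting Step 1.

{\sc Step 3}: {\em The discs.}
List the $N$ points of $D_k$. Pass to a subsequence along which their mutual distances converge in $[0,\infty]$, and group together points whose distance tends to zero. Choose one point in each group and take the disc of Lemma \ref{lem:chart} there. Shrink these discs by a fixed factor. By Steps 1 and 2, we may arrange that they are embedded and disjoint, and that the local limits vanish only at the origin. This proves (a).

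By (a), $u_k$ is uniformly bounded on $\partial\Sig_k^\circ$. On $\Sig_k^\circ$ it is non-positive and superharmonic, and it tends to zero at the punctures. The minimum principle gives (b).
\end{proof}

\subsection{Convergence on the necks}
\begin{proof}[Proof of Theorem \ref{thm:gromov}]
In case (b) the curves are smooth, and $0<K_k\le3+a$. Klingenberg's estimate for orientable even-dimensional manifolds of positive curvature \cite[Chapter 5]{CE} bounds the injectivity radius below. The area is fixed, so the diameter is bounded. All derivatives of $K_k$ and $\Phi_k$ are bounded, by the discussion of local limits. So a subsequence converges smoothly up to diffeomorphisms, as in \cite{GPY}. Uniformizing the complex structures gives smooth convergence on $\P^1$. The limit is a vortex by Proposition \ref{prop:thick}(a).

Now consider case (a), and apply Proposition \ref{prop:thick}.

{\sc Step 1}: {\em The limit curve.}
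Mark the points $Z_k=\bigcup_jf_k^j(\{0,\pm\frac18\})$. A component that meets $D_k$ has at least three marked points, and every other component is hyperbolic. So $(C_k,Z_k)$ is a stable marked curve. A subsequence converges to a stable marked curve $(C,Z)$, and we regard the $C_k$ as fibers of its universal deformation. Let $\nu_k$ be the complete metric of curvature $\kappa_k$ on $\Sig_k\setminus Z_k$. These metrics converge smoothly on compact subsets of $\Sig\setminus Z$ to its complete metric $\nu$ of curvature $\kappa$ (see \cite{W}).

{\sc Step 2}: {\em The discs converge to embedded discs in $\Sig$.}
Let $\D'=\D\setminus\{0,\pm\frac18\}$. By the Schwarz lemma, $f_k^j:\D'\to\Sig_k\setminus Z_k$ does not increase hyperbolic lengths. A point close to one of the three punctures of $\D'$ lies on a short loop around it. By the collar lemma, its image lies in the standard cusp neighborhood of the corresponding marked point.

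A compact subset of $\D'$ is therefore mapped within bounded distance of two different cusp neighborhoods. So its image cannot go far into a cusp or a neck, and it stays in a compact subset of $\Sig\setminus Z$. Near the three punctures the images stay in fixed coordinate discs. Hence a subsequence of $f^j_k$ converges on $\D$ to a holomorphic map $f^j:\D\to\Sig$. It is not constant, because the three marked points have distinct limits. By Hurwitz's theorem the $f^j$ are embeddings with disjoint images. It follows that $D_k$ converges to a divisor $D$ on $\Sig$, and that $(\mu_k,\Phi_k)$ converges smoothly on $\bigcup f^j(\D)$.

{\sc Step 3}: {\em Comparison with the hyperbolic metric.}
On $\Sig_k^\circ$ write $\mu_k=e^{w_k}\nu_k$, so that \eqref{eq:hyp} holds. By Proposition \ref{prop:thick}(b), $\tilde w_k-w_k$ is uniformly bounded. By Step 2, $\tilde w_k$ is uniformly bounded on $\partial\Sig^\circ_k$. By Lemma \ref{lem:decay}, it tends to zero at the nodes of $C_k$. At an interior maximum of $\tilde w_k$, \eqref{eq:hyp} gives $w_k\le0$, and at an interior minimum it gives $w_k\geq0$. So $w_k$ is uniformly bounded on $\Sig_k^\circ$.

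Interior estimates for \eqref{eq:hyp} now give a subsequence that converges smoothly on compact subsets of $\Sig$. In the limit, $u$ and $\log(\mu/\nu)$ are bounded near the nodes. So the limit is a stable vortex.
\end{proof}

\section{Gluing at the nodes}\label{sec:glue}

\begin{theorem}\label{thm:glue}
Let $(\mu,u)$ be a stable vortex with $\kappa<0$ on a pair $(C,D)$ with finite automorphism group. Suppose $(C_k,D_k)\to(C,D)$ and $(a_k,\kappa_k)\to(a,\kappa)$. Then for large $k$ there are stable vortices on $(C_k,D_k)$, with constants $(a_k,\kappa_k)$, that Gromov converge to $(\mu,u)$.
\end{theorem}

As in \cite[Section 7.4]{V}, we correct an approximate solution, and the main point is a bound on the inverse of the linearization that does not depend on the length of the necks. Here the metric is corrected as well, and we obtain the bound from the maximum principle.

\begin{proof}
{\sc Step 1}: {\em Approximate solutions.}
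Let $\beta_R$ be a cut-off function on $\Sig$ that equals $1$ up to distance $R$ into each cusp and $0$ beyond distance $R+1$. We choose it with derivatives bounded independently of $R$. Define $(\hat\mu_k,\hat u_k)$ on $\Sig_k$ as follows.

Outside the necks, transport $(\mu,u)$ by the trivialization. Near $p_j$, add $\log|P_k(z)/z^{n_j}|^2$ to $u$, where $P_k$ is the monic polynomial that defines $D_k$ there. On a neck $A_{t_k}$, use $(e^{\beta_Rw}\nu_{t_k},\beta_Ru)$, where $\nu_{t_k}$ has curvature $\kappa_k$. These definitions overlap on fixed annuli, where their differences tend to zero smoothly, and we join them by fixed cut-off functions. The errors are the smooth functions
$$E'_k=\hat\Delta\hat u_k+\hat B_k\ \ (\text{away from }D_k),\qquad E''_k=\hat K_k-\kappa_k-a_k(\hat\Delta\hat\Phi_k+\hat B_k).$$
They vanish on the part of each neck where $\beta_R=0$. By Lemma \ref{lem:decay}, the upper limit as $k\to\infty$ of their supremum norms tends to zero as $R\to\infty$. So we can choose $R=R_k\to\infty$ such that $E_k',E_k''\to0$ uniformly. The function $\hat B_k$ has compact support in $\Sig_k$. It is small far out in the necks, uniformly in $k$.

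{\sc Step 2}: {\em The equation for the correction.}
We drop the index $k$ in this step. We look for a solution $(e^W\hat\mu,\hat u+\eta)$ with
$$W=|\kappa|\xi+a\eta-a\hat\Phi(e^\eta-1).$$
Equations \eqref{eq:V1} and \eqref{eq:V2} become
$$\hat\Delta\xi=e^W-1+(E''+aE')/|\kappa|,\qquad \hat\Delta\eta=\hat B-(1-\hat\Phi e^\eta)e^W-E'.$$
For $Y=(\xi,\eta)$ this has the form $\hat\Delta Y=M(\hat\Phi)Y+Q(\hat\Phi,Y)+E$. Here $Q$ is a smooth function that vanishes to second order at $Y=0$, and
$$M(\Phi)Y=(\dot W,\ \Phi\eta-B\dot W),\qquad \dot W=|\kappa|\xi+aB\eta .$$
At the zero level $\Phi=1$ of the moment map, $M(1)=\operatorname{diag}(|\kappa|,1)$ is positive. By Lemma \ref{lem:res}, $\hat\Delta-M(1)$ has an inverse $T$ on bounded continuous functions, of norm at most $\max(1,|\kappa|^{-1})$. Putting $Y=TU$, we must solve
\begin{equation}\label{eq:fix}
\mathcal LU=Q(\hat\Phi,TU)+E,\qquad \mathcal L:=\operatorname{Id}-(M(\hat\Phi)-M(1))T .
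\end{equation}

{\sc Step 3}: {\em For large $k$ the operators $\mathcal L_k$ have uniformly bounded inverses.}
The matrix $M(\hat\Phi_k)-M(1)$ is bounded by a fixed multiple of $|\hat B_k|$, and so has compact support. By interior estimates, $\mathcal L_k$ is a compact perturbation of the identity. It is therefore enough to exclude a sequence with $\|U_k\|_\infty=1$ and $\mathcal L_kU_k\to0$.

For such a sequence, $Y_k=T_kU_k$ is bounded, and there are points where $|\hat B_k||Y_k|$ is bounded below. These points stay in a compact subset of $\Sig$, since $\hat B_k$ is small far out in the necks. So a subsequence of $Y_k$ converges locally to a non-zero bounded solution of $\Delta Y=M(\Phi)Y$ on $\Sig$. This is \eqref{eq:lin} with $\lambda=0$. The automorphism group is finite, so the field $X$ of Lemma \ref{lem:ker} is zero. Thus $\eta=0$ and $\xi$ is locally constant. Then $|\kappa|\xi=\Delta\xi=0$, a contradiction.

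{\sc Step 4}: {\em Conclusion.}
By Step 3 and the contraction mapping principle, \eqref{eq:fix} has a solution with $\|U_k\|_\infty=O(\|E_k\|_\infty)$. Then $Y_k$ is bounded and smooth, and gives a stable vortex on $(C_k,D_k)$. On compact subsets of $\Sig$ the errors tend to zero smoothly, and hence so does $Y_k$.
\end{proof}

\section{Correspondence between vortices and polystable pairs}\label{sec:HK}

Put $\sigma=\sqrt{|\kappa|/a}$. Then $(\eps,\sigma)$ are coordinates on $\mathcal P$, with $a=\eps/(1-\sigma)$, and
$$\mathcal P=\{(\eps,\sigma):\ \eps>0,\ \ 0<\sigma<1,\ \ \eps(1+\sigma)N>\chi\}.$$

\subsection{Smooth curves}
We first describe how solutions on a fixed smooth pair can degenerate.

\begin{lemma}\label{lem:closed}
Let $(C,D)$ be a pair with $C$ smooth, and with $D$ GIT stable if $g=0$. Suppose it carries vortices whose constants converge to $(a,\kappa)\in\mathcal P$. Then either $(C,D)$, or $(\C,n_j\cdot0)$ for some $j$, carries a vortex with constants $(a,\kappa)$. In the second case $\eps n_j=1$.
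\end{lemma}
\begin{proof}
Take a Gromov limit, on a pair $(C',D')$. Each $p_j$ converges to a smooth point of $C'$.

Suppose $C'$ has a node. Its necks are annuli in the fixed hyperbolic surface $C\setminus\{p_j\}$, with moduli tending to infinity. The lengths of closed geodesics on this surface are bounded below. So for large $k$ the core of the neck bounds a disc in $C$ containing at most one $p_j$. Hence one side of the node is a tree of rational curves that contains the limit of at most one $p_j$. This tree has a component isomorphic to $\C$. The divisor on it is non-zero, because $\C$ is not hyperbolic. So we are in the second case, and $\eps n_j=1$ by Proposition \ref{prop:sym}.

Suppose $C'$ is smooth. If $g\geq1$, then $(C,p_1)$ is a stable marked curve, so a subsequence of the isomorphisms from $C$ to the fibers converges. Thus $(C',D')\simeq(C,D)$. If $g=0$, then $\gamma_kD\to D'$ for M\"obius transformations $\gamma_k$. If these diverge, then along a subsequence all but at most one of the $p_j$ have the same limit. That limit has multiplicity greater than $N/2$, contradicting Theorem \ref{thm:known}(b). So again $(C',D')\simeq(C,D)$.
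\end{proof}

\begin{proposition}\label{prop:smooth}
Let $(C,D)$ be a pair with $C$ smooth, let $n=\max n_j$, and fix constants in $\mathcal P$.
\begin{enumerate}
\item If $\eps n<1$, and $D$ is GIT stable in case $g=0$, then $(C,D)$ carries a vortex.
\item If $(C,D)$ carries a vortex, then $\eps n<1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume first that $g\geq1$ or that $D$ is GIT stable. Let $\mathcal S\subset\mathcal P$ be the set of constants for which $(C,D)$ carries a vortex. It is open by Theorem \ref{thm:glue}. By Lemma \ref{lem:closed}, it is closed in the complement of the lines $\eps n_j=1$.

{\sc Step 1}: {\em Proof of {\rm(a)}.}
The set $\mathcal P\cap\{\eps n<1\}$ is connected, so it suffices to find one point of $\mathcal S$ in it. For $g\geq1$, use Theorem \ref{thm:known}(d) with $an<1$ and $v$ large.

For $g=0$, fix $v>N$ and take the vortex $(\mu,u)$ with $a_0=2/N$ and $\kappa=0$ from Theorem \ref{thm:known}(c). Choose $\psi$ with $\Delta\psi=B-N/v$. For $a$ near $a_0$, put $\kappa=(2-aN)/v$. Then $((1+\Delta\xi)\mu,u+\eta)$ is a vortex with constants $(a,\kappa)$ if, for some constant $\lambda$,
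\begin{gather*}
\log(1+\Delta\xi)+\kappa\xi+a(\Phi e^\eta-\eta)-a_0\Phi+(a-a_0)\psi=\lambda,\\
\Delta\eta=B-(1-\Phi e^\eta)(1+\Delta\xi).
\end{gather*}
We solve for $(\xi,\eta,\lambda)$ in H\"older spaces, with $\int\xi\mu=0$. The linearization at $a=a_0$ is the system \eqref{eq:lin}. It is elliptic of index zero, and it is injective by Lemma \ref{lem:ker}. So there are solutions for $a$ slightly larger than $a_0$. Their constants lie in $\mathcal P$, and $\eps n<an<1$.

{\sc Step 2}: {\em Proof of {\rm(b)}.}
If $g=0$ and $D$ is not GIT stable, the claim follows from Theorem \ref{thm:known}(b) and Proposition \ref{prop:sym}. Otherwise, suppose $\mathcal S$ has a point with $\eps n\geq1$. Since $\mathcal S$ is open, we may assume that $\eps n>1$ and $\eps n_j\neq1$ for all $j$. Then $\eps N>\chi$. So the whole segment $\{\eps\}\times(0,1)$ lies in $\mathcal P$, and therefore in $\mathcal S$.

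Let $\sigma\to0$. Then $a\to\eps$, $\kappa\to0$ and $v\to\infty$, so Proposition \ref{prop:thick} applies. Take a base point of multiplicity $n$. The injectivity radius there is bounded below, and all derivatives of $K$ and $\Phi$ are bounded. By the Cheeger--Gromov theorem (see \cite{Ham}), a subsequence has a smooth complete pointed limit. The limit is not compact, since $v\to\infty$. It solves \eqref{eq:V1} and \eqref{eq:V2} with constants $(\eps,0)$, for a divisor $D'$ with $n\le\deg D'\le N$. By Proposition \ref{prop:thick}(b), $u$ is bounded outside a compact set.

Put $e=G+B^2$, so that $K=\eps e\geq0$. The Cohn-Vossen inequality gives $\eps\int e\mu\le1$. On the other hand, $e\mu=\delta_{D'}+dd^c(\Phi-u)$. For a compactly supported $\beta$ that equals $1$ near $D'$, it follows that
$$\int\beta e\mu=\deg D'+\int B\langle d\beta,du\rangle\mu .$$
Outside a compact set, $B|du|=B\sqrt{G/\Phi}$ is bounded by a multiple of the integrable function $e$. Letting $\beta\to1$ with $|d\beta|\le1$, we obtain $\int e\mu=\deg D'\geq n$. So $\eps n\le1$, a contradiction.
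\end{proof}

\subsection{Surfaces with cusps}

\begin{theorem}[Hitchin--Kobayashi correspondence]\label{thm:HK}
Let $-a<\kappa<0$. Let $\Sig'$ be a connected compact Riemann surface with at least one puncture, and let $D'$ be an effective divisor on it. Then $(\Sig',D')$ carries a vortex with constants $(a,\kappa)$ if and only if it is strictly stable or a critical tail. The vortex is unique in the first case, and unique up to dilations in the second.
\end{theorem}
\begin{proof}
If $D'=0$, this is the uniformization theorem. So let $N=\deg D'\geq1$.

Suppose $(\Sig',D')=(\C,n\cdot0)$. It is not strictly stable. Necessity of $\eps n=1$ and uniqueness are in Proposition \ref{prop:sym}. For existence, assume $\eps n=1$, and take a smooth curve of genus two with the divisor $np$. By Proposition \ref{prop:smooth}, it carries vortices for all smaller values of $\eps$, but none for the given constants. So the second case of Lemma \ref{lem:closed} occurs.

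In all other cases, attach a smooth curve of genus two at each puncture of $\Sig'$. This gives a pair $(C,D')$ of genus at least two with finite automorphism group, and the constants lie in $\mathcal P$. Each attached component carries exactly one vortex, its hyperbolic metric. So vortices on $(\Sig',D')$ are the same as stable vortices on $(C,D')$. Choose pairs $(C_k,D_k)\to(C,D')$ with $C_k$ smooth and with the same multiplicities as $D'$.

{\sc Step 1}: {\em Uniqueness, and necessity of $\eps n_j<1$.}
By Theorem \ref{thm:glue}, any stable vortex on $(C,D')$ is the limit of vortices on $(C_k,D_k)$ with the same constants. These are unique by Theorem \ref{thm:known}(a), so the limit is unique. Also $\eps n_j<1$, by Proposition \ref{prop:smooth}(b).

{\sc Step 2}: {\em The $\eps$-degree must be positive.}
This can fail only if $\Sig'=\C$ and $\eps N\le1$. Suppose a vortex exists in this case. By Theorem \ref{thm:glue} we can decrease $\eps$ slightly, so we may assume $\eps N<1$.

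Let $C''$ be the attached curve, $p\in C''$ the attaching point, and $z$ a coordinate centered at $p$. Let $D_t$ be the image of $D'\subset\C$ in $C''$ under multiplication by a small number $t$. As $t\to0$, the pairs $(C'',D_t)$ converge to $(C,D')$ in the blow-up of $C''\times\D$ at $(p,0)$. In the product family they converge to $(C'',Np)$, which carries a vortex by Proposition \ref{prop:smooth}(a). Theorem \ref{thm:glue} thus gives two families of vortices on $(C'',D_t)$ with the same constants. The diameter tends to infinity in the first family and is bounded in the second. This contradicts Theorem \ref{thm:known}(a).

{\sc Step 3}: {\em Existence.}
Suppose $(\Sig',D')$ is strictly stable. Then all components of $(C,D')$ and of $(C_k,D_k)$ are strictly stable. By Proposition \ref{prop:smooth}(a), the pairs $(C_k,D_k)$ carry vortices. A subsequence Gromov converges to a stable vortex on some pair $(\tilde C,\tilde D)$. This pair is $\eps$-polystable, by Proposition \ref{prop:smooth}(b) and the necessary conditions already proved. By Lemma \ref{lem:st}, the sequence $\st(C_k,D_k)$ converges to both $\st(\tilde C,\tilde D)$ and $\st(C,D')$. Since $\Qm$ is Hausdorff and $\st$ is injective, $(\tilde C,\tilde D)\simeq(C,D')$.
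\end{proof}

\section{A homeomorphism between quasimaps and gravitating vortices}\label{sec:homeo}

\begin{proof}[Proof of Theorems \ref{thm:cpt} and \ref{thm:main}]
Let $\mathcal M$ denote $\Qm$ in case (a) and $\GIT$ in case (b). It is compact and metrizable. We construct an injective map $\Pi:\GV\to\mathcal M$ with dense image, which takes Gromov convergent sequences to convergent sequences with the corresponding limit.

Such a map is continuous. It is also closed. Indeed, let $F$ be closed, and suppose $x_k\in F$ and $\Pi(x_k)\to y$. By Theorem \ref{thm:gromov}, a subsequence Gromov converges to some $x$. Then $x\in F$ and $\Pi(x)=y$. So $\Pi$ is a homeomorphism onto $\mathcal M$, and we set $\Psi=\Pi^{-1}$.

{\em Case {\rm(a)}: $\kappa<0$ and $\eps N>\chi$.}
We claim that a pair carries a stable vortex exactly when it is $\eps$-polystable, and that the vortex is unique up to automorphisms of the pair. For singular curves this is Theorem \ref{thm:HK}, applied to each component. For smooth curves it follows from Proposition \ref{prop:smooth} and Theorem \ref{thm:known}(a). Here we use that, in genus zero, $\eps n_j<1$ and $\eps N>2$ imply GIT stability. Define $\Pi=\st(C,D)$. By Lemma \ref{lem:st}, it is bijective and preserves limits.

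{\em Case {\rm(b)}: $g=0$, and $\kappa\geq0$ or $\eps N\le2$.}
A stable vortex on a smooth curve has a GIT polystable divisor, and we let $\Pi$ be the class of this divisor.

Suppose a singular curve carries a stable vortex. Then $\kappa<0$. The curve is a tree, so it has at least two components isomorphic to $\C$. By Theorem \ref{thm:HK}, each has degree at least $1/\eps$. Hence $\eps N=2$, and there are exactly two of them. Both are critical tails, of degree $N/2$. Any further component would be a copy of $\C^*$ without zeros, which is not hyperbolic. So the curve is the union of the two tails. When $\eps N=2$ and $N$ is even, Theorem \ref{thm:HK} gives exactly one such stable vortex up to isomorphism. We let $\Pi$ send it to the class of $\frac N2(0+\infty)$. By Proposition \ref{prop:sym}, this divisor then carries no vortex on $\P^1$.

The map $\Pi$ is injective, by Theorem \ref{thm:known}(a) and Proposition \ref{prop:sym}. Its image contains the dense set of GIT stable divisors. For $\kappa\geq0$ this is Theorem \ref{thm:known}(c). For $\kappa<0$ it is Proposition \ref{prop:smooth}(a), since $\eps n_j<\eps N/2\le1$.

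The map $\Pi$ preserves a limit on a smooth curve, because the divisors converge. Suppose the limit is the singular solution. We can take the curves to be $\{xy=t_k\}\subset\P^1\times\P^1$, with half of the points of $D_k$ tending to $x=\infty$ and the other half to $y=\infty$. If $t_k\neq0$, then $x$ is a coordinate on the curve, and in this coordinate $D_k\to\frac N2(0+\infty)$. If $t_k=0$, the $k$-th term is the singular solution itself. So $\Pi$ preserves this limit too.

Finally, the solutions on smooth curves correspond in case (a) to the smooth pairs with all $\eps n_j<1$. This set is open, and it is dense unless $\eps=1$. In case (b) they correspond to the complement of at most one point, and this complement contains the stable locus.
\end{proof}

\begin{remark}\label{rem:weak}
The condition $c+\alpha\tau^2>0$ cannot be dropped. Let $g\geq2$. For every weight $0<\eps\le1$, the space $\Qm$ contains pairs with a component $\C^*$ that carries $N'\geq1$ base points. By \eqref{eq:area}, a vortex on this component has area $aN'/|\kappa|$, and this area exceeds $N'$. So the component carries no vortex if $\kappa+a\le0$. In that range Step 1 of Proposition \ref{prop:thick} also breaks down. We expect limits with holonomy at the nodes, as in \cite{MT}, but we do not prove this.
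\end{remark}

\appendix
\section{Some analytic results}

\begin{lemma}[Conformal discs]\label{lem:chart}
For every $\Lambda>0$ there are $r_0,\Lambda'>0$ with the following property. Let $x$ be a point of a complete oriented surface with $|K|\le\Lambda$. Then there is a holomorphic immersion $f=\exp_x\circ\tilde f$ of the unit disc $\D$, whose pulled back density lies between $1/\Lambda'$ and $\Lambda'$. Here $\tilde f$ is an embedding into the tangent plane, $\tilde f(0)=0$, and $\tilde f(\frac12\D)$ contains the ball of radius $r_0$.
\end{lemma}
\begin{proof}
Pull the metric back to the ball of radius $\Lambda^{-1/2}$ in the tangent plane. Solve $\Delta\psi=K$ there, with zero boundary values. Comparison with the squared distance from the origin bounds $\psi$ in terms of $\Lambda$. The metric $e^\psi\mu$ is flat, and uniformly equivalent to $\mu$. Its exponential map at the origin is holomorphic, and is defined on a disc of definite radius. It is injective, because the developing map of the ball is a left inverse. Rescaling this disc gives $\tilde f$.
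\end{proof}

\begin{lemma}[{\cite[Section 4, proof of Theorem 4.3]{CGT}}]\label{lem:loop}
Consider complete manifolds with uniformly bounded sectional curvature, and points $x_k$ at which the injectivity radius tends to zero. For every $r_0>0$, the number of points of $\exp_{x_k}^{-1}(x_k)$ in the ball of radius $r_0$ tends to infinity.
\end{lemma}

\begin{lemma}\label{lem:res}
Let $\Sig$ be a punctured compact surface with a metric that equals $\nu_0$ near the punctures, and let $b>0$. For each bounded continuous $U$, there is a unique bounded $Y\in W^{2,p}_{loc}$, $p>2$, with $(\Delta-b)Y=U$. It satisfies $\|Y\|_\infty\le\|U\|_\infty/b$.
\end{lemma}
\begin{proof}
Solve the Dirichlet problem on an exhaustion of $\Sig$. The maximum principle gives the bound, and interior estimates give a limit. For uniqueness, choose a smooth function $\gamma\geq0$ that equals $\log\log|x|^{-2}$ near each puncture. It is proper and $\Delta\gamma$ is bounded. If $Y$ is bounded and $\Delta Y=bY$, then $\pm Y-\delta\gamma$ attains its maximum for each $\delta>0$. At that point $\pm bY\le\delta\sup|\Delta\gamma|$. Letting $\delta\to0$ gives $Y=0$.
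\end{proof}

\end{document}
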